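\documentclass[10pt,reqno]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\uL}{\underline{L}}
\newcommand{\uchi}{\underline{\chi}}
\newcommand{\ucalH}{\underline{\mathcal{H}}}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\mean}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\textsc{Penrose Inequality between Black Hole and Cosmological Horizons on a Null Hypersurface}}
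\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Penrose inequality in a $4$-dimensional spacetime with a positive cosmological constant $\Lambda$, under the dominant energy condition. In particular, we consider a smooth null hypersurface which joins a black hole apparent horizon $\Sigma_0$ to a cosmological apparent horizon $\Sigma_1$. We show that $|\Sigma_0|+|\Sigma_1|+\sqrt{|\Sigma_0||\Sigma_1|}\leq 12\pi/\Lambda$, with no assumption of symmetry, convexity or smallness. Every Schwarzschild--de Sitter black hole attains equality, and equality forces both horizons to be round spheres. The proof compares each generator of the null hypersurface with a null geodesic of a model spacetime, whose angular momentum is found by solving a nonlinear elliptic equation on the sphere.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec 1}

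This paper is concerned with the Penrose inequality in the presence of a positive cosmological constant $\Lambda$.

The inequality proposed in \cite{P1973} bounds the area of a black hole by the mass measured at infinity. When $\Lambda>0$, the place of infinity is taken by the cosmological horizon \cite{GH1977}. In a Schwarzschild--de Sitter spacetime, the areas of the black hole horizon $\Sigma_0$ and the cosmological horizon $\Sigma_1$ attain equality in
\begin{align}
|\Sigma_0|+|\Sigma_1|+\sqrt{|\Sigma_0||\Sigma_1|}\leq\frac{12\pi}{\Lambda}.
\label{eqn penrose}
\end{align}
The Hawking mass of a horizon of area $4\pi r^2$ is $\frac r2(1-\frac{\Lambda}{3}r^2)$. If $|\Sigma_1|>|\Sigma_0|$, then \eqref{eqn penrose} says precisely that the mass measured at the cosmological horizon is at least the mass of the black hole. Thus \eqref{eqn penrose} is the Penrose inequality for $\Lambda>0$. It is also a sharp form, for a black hole, of the entropy bound of \cite{B2001}.

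Area bounds for one horizon were obtained in \cite{BGH1984} for static spacetimes, and in \cite{HSN1994} for outer trapping horizons. Maeda, Koike, Narita and Ishibashi \cite{MKNI1998} bounded the total area of the two event horizons by $12\pi/\Lambda$, under global hypotheses which include cosmic censorship. Such bounds are examined for rotating exact solutions in \cite[section 7]{GPP2005}, and a Penrose inequality for a mass-type invariant of time symmetric data is proved in \cite{ABM2026}. For $\Lambda\leq0$, the recent preprints \cite{O2026a} \cite{O2026b} \cite{O2026c} establish the Penrose inequality without time symmetry, and \cite{WW2026} settles the case of null shells in the Minkowski spacetime. These results concern a mass defined at infinity and do not cover \eqref{eqn penrose}. In fact the direct analogue of the positive mass theorem for $\Lambda>0$ is false \cite{BMN2011}.

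We consider two horizons joined by a null hypersurface, as in Penrose's original setting. For $\Lambda=0$, monotonicity formulae along a null hypersurface were studied in \cite{LV1983} \cite{Be1997} \cite{S2008} \cite{MS2016}. They share one obstacle: the foliation along which the mass is monotone does not have the right geometry at its far end. Christodoulou and Sauter suggested removing this obstacle by varying the null hypersurface, and Alexakis \cite{A2015} used such a variation near the Schwarzschild spacetime. Le \cite{L2022} computed its effect with spherical harmonics. He found that moving the initial leaf along the horizon changes the geometry at the far end by a second order operator on the sphere, which is invertible up to finitely many modes. See also \cite{L2024}.

The same obstacle appears for $\Lambda>0$, see subsection \ref{subsec obstacle}, and we overcome it with the degree of freedom analysed in \cite{L2022}. In a general spacetime the given null hypersurface cannot be moved by a finite amount. We therefore keep it fixed and move the null hypersurface of the model with which it is compared. The deformation is recorded by the angular momentum of the generators, which is a vector field on the sphere. It has to solve a nonlinear elliptic equation, whose finite dimensional obstruction is absorbed by the parameters of the model. Our main results are as follows.

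\begin{theorem}[Sketch of theorem \ref{thm main}]
Let $(M,g)$ be a $4$-dimensional spacetime satisfying the dominant energy condition with $\Lambda>0$. Suppose that a smooth null hypersurface joins two closed surfaces $\Sigma_0$ and $\Sigma_1$, and that the outward null expansion transversal to it is nonpositive on $\Sigma_0$ and nonnegative on $\Sigma_1$. Then inequality \eqref{eqn penrose} holds.
\end{theorem}

\begin{theorem}[Sketch of theorem \ref{thm equality}]
If equality holds in \eqref{eqn penrose}, then $\Sigma_0$ and $\Sigma_1$ are round spheres with vanishing transversal null expansion, and no matter crosses the null hypersurface.
\end{theorem}

To our knowledge, \eqref{eqn penrose} has not been proved before for dynamical spacetimes without assuming symmetry or the existence of a special foliation.

Some further ideas in the proof have earlier sources. Section \ref{sec variation} is a weighted version of the argument of Ludvigsen and Vickers \cite{LV1983} in the form given by Bergqvist \cite{Be1997}. Testing the energy condition against a substitute for the static Killing field is in the spirit of \cite{BK2010}. The way in which the shear compensates for a nonuniform expansion was suggested by the proof of the almost-Schur lemma \cite{DT2012}. Our complex model is the Taub--NUT--de Sitter family, see \cite{GP2009}, and lemma \ref{lem apriori} uses the similarity principle of Bers and Vekua \cite{V1962}. Logically the proof depends only on the null structure equations, linear elliptic theory on the sphere and the Leray--Schauder degree.

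\section{Geometry of a null hypersurface between two horizons}\label{sec geometry}

In this section we fix the setting, collect the basic equations, and describe the obstacle to a direct monotonicity argument.

\subsection{Affine foliation and horizon conditions}

Let $(M,g)$ be a smooth time-oriented $4$-dimensional Lorentzian manifold with Einstein tensor $G$, and set $T=G+\Lambda g$. The dominant energy condition states that $T(V_1,V_2)\geq0$ for all future directed causal vectors $V_1,V_2$. Rescaling $g$, we assume $\Lambda=3$ until section \ref{sec main}.

Let $\Sigma$ be a closed connected oriented surface, and let $\ucalH\cong[0,1]\times\Sigma$ be a smooth null hypersurface whose generators are the curves $s\mapsto(s,x)$. We choose $s$ to be affine on each generator, so that $\uL=\partial_s$ is geodesic. Let $\Sigma_s$ be the level sets of $s$. Denote their metric, area form and Gauss curvature by $\gamma$, $\epsilon$ and $K$. Let $L$ be the null normal of $\Sigma_s$ with $g(L,\uL)=2$. For $V_1,V_2$ tangent to $\Sigma_s$, define
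\begin{align*}
\uchi(V_1,V_2)=g(\nabla^g_{V_1}\uL,V_2),
\quad
\chi(V_1,V_2)=g(\nabla^g_{V_1}L,V_2),
\quad
\eta(V_1)=\tfrac12g(\nabla^g_{V_1}\uL,L),
\quad
\theta=\tr\uchi.
\end{align*}
We regard these as $s$-dependent tensors on $\Sigma$. A prime denotes $\partial_s$ acting on covariant tensors, so $\gamma'=2\uchi$ and $\epsilon'=\theta\epsilon$. The inner product $(\cdot,\cdot)$, the divergence and the Hodge star $*$ are those of $\gamma$. The subscripts $0$ and $1$ indicate the values at the two ends.

\begin{definition}\label{def horizon}
We say that $\ucalH$ satisfies the horizon conditions if $\tr\chi\leq0$ on $\Sigma_0$ and $\tr\chi\geq0$ on $\Sigma_1$.
\end{definition}

In the typical situation $\uL$ is past directed and points outwards. Then $\Sigma_0$ is weakly outer trapped, and $\Sigma_1$ lies on or inside the past cosmological apparent horizon. However we require neither a time orientation of $\uL$ nor a sign of $\theta$. Hence the definition is invariant under exchanging the two ends, which replaces $(s,\uL,L)$ by $(1-s,-\uL,-L)$.

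\subsection{Basic equations and null data sets}

Introduce $\calE=T(\uL,\uL)$, $\nu=-T(\uL,L)$, and the $1$-form $j=T(\uL,\cdot)$ on $\Sigma_s$. The Raychaudhuri equation, the Damour equation and the propagation equation of $\tr\chi$ read
\begin{align}
\theta'+|\uchi|^2&=-\calE,
\label{eqn ray}
\\
\eta'+\theta\eta+\Div\uchi-\ed\theta&=j,
\label{eqn damour}
\\
(\tr\chi\,\epsilon)'&=2\big(K-\Div\eta-|\eta|^2-3-\tfrac12\nu\big)\epsilon.
\label{eqn cross}
\end{align}
We refer to \cite{GJ2006} for their derivation, and to \cite[subsection 2.5]{L2022} for the vacuum case in the present conventions. For $a>0$ and $Z$ tangent to $\Sigma_s$, the vector $\frac a2L+Z-\frac{|Z|^2}{2a}\uL$ is null, with time orientation opposite to that of $\uL$. The dominant energy condition thus gives
\begin{align}
\frac a2\nu-(j,Z)+\frac{|Z|^2}{2a}\calE\geq0
\quad\text{for all $a>0$ and all $Z$.}
\label{eqn dec}
\end{align}
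Equivalently, $\calE\geq0$, $\nu\geq0$ and $|j|^2\leq\calE\nu$.

\begin{definition}\label{def data}
A null data set on $\Sigma$ is a smooth family $(\gamma,\eta,\nu)$, $s\in[0,1]$, of metrics, $1$-forms and functions, such that \eqref{eqn dec} holds when $\uchi=\frac12\gamma'$ and $\calE$, $j$ are defined by \eqref{eqn ray}, \eqref{eqn damour}. Its flux is the $2$-form
\begin{align*}
\Phi=\int_0^1\big(K-\Div\eta-|\eta|^2-3-\tfrac12\nu\big)\epsilon\,\ed s.
\end{align*}
\end{definition}

By \eqref{eqn cross}, the horizon conditions imply that $\Phi\geq0$ at every point of $\Sigma$.

\subsection{The obstacle at the far end}\label{subsec obstacle}

Suppose that $\Phi\geq0$. Equation \eqref{eqn ray} shows that $\sqrt\epsilon$ is concave in $s$. Integrating $\Phi$ over $\Sigma$, we obtain
\begin{align}
\int_\Sigma K\epsilon\geq3\int_0^1|\Sigma_s|\,\ed s\geq|\Sigma_0|+|\Sigma_1|+\int_\Sigma\sqrt{\epsilon_0\epsilon_1}.
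\label{eqn LV}
\end{align}
This is the argument of \cite{LV1983} \cite{Be1997}. By the Gauss--Bonnet theorem it shows that $\Sigma$ is a sphere, which we assume from now on.

The last term in \eqref{eqn LV} is strictly smaller than $\sqrt{|\Sigma_0||\Sigma_1|}$ unless $\epsilon_1$ is a constant multiple of $\epsilon_0$. Thus \eqref{eqn LV} proves \eqref{eqn penrose} only if the generators arrive at $\Sigma_1$ with the right distribution of area. This condition is the counterpart of the asymptotic roundness studied in \cite{L2022}.

\subsection{Complex coframe along the generators}

Choose a local oriented orthonormal coframe $E^1,E^2$ of $\Sigma_1$ and extend it by $(E^i)'=E^i\circ\uchi$, where $\uchi$ is viewed as an endomorphism. It remains orthonormal for all $s$. Set $E=E^1+iE^2$. Another choice of the coframe multiplies $E$ by a unit complex function independent of $s$. Hence $E$ is a global $1$-form with values in the Hermitian line bundle $T\Sigma_1$. We write sections $W$ of this bundle locally as complex functions. Each of them defines a $1$-form $W^\flat=\re(\bar WE)$ on every $\Sigma_s$, and $*W^\flat=\im(\bar WE)$.

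Since $\uchi$ is symmetric, there is a complex shear $\varsigma$ with $|\uchi|^2=\frac12\theta^2+2|\varsigma|^2$ and
\begin{align}
E'=\tfrac12\theta E+\varsigma\bar E,
\qquad
E''=-\tfrac12\calE E+(\varsigma'+\theta\varsigma)\bar E.
\label{eqn jacobi}
\end{align}
The second formula follows from the first and \eqref{eqn ray}. For complex $1$-forms, introduce the symmetric real bilinear pairing
\begin{align*}
[\psi_1,\psi_2]=\tfrac12\im(\bar\psi_1\wedge\psi_2),
\qquad\text{so that}\qquad
[\psi,\psi]=\re\psi\wedge\im\psi.
\end{align*}
For complex coefficients we have
\begin{align}
[\alpha_1E+\beta_1\bar E,\alpha_2E+\beta_2\bar E]=\re(\bar\alpha_1\alpha_2-\bar\beta_1\beta_2)\epsilon,
\qquad
\re(\alpha E)\wedge\im(\beta E)=\re(\bar\alpha\beta)\epsilon.
\label{eqn algebra}
\end{align}

Let $\varpi$ be the connection form of $\gamma$ in this coframe. Then for every $1$-form $Z$,
\begin{align}
\ed E=-i\varpi\wedge E,
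\qquad
\ed\varpi=-K\epsilon,
\qquad
(\Div\uchi-\ed\theta,Z)\epsilon=\varpi'\wedge Z.
\label{eqn cartan}
\end{align}
To see the third formula, differentiate the first to get $\ed E'+i\varpi\wedge E'=-i\varpi'\wedge E$. The left side is the covariant exterior derivative of $\uchi$. Its real and imaginary parts are $(\Div\uchi-\ed\theta,E^2)\epsilon$ and $-(\Div\uchi-\ed\theta,E^1)\epsilon$, and the formula follows. We reserve the symbol $\nabla=\ed+i\varpi_1$ for the Levi-Civita connection of $\Sigma_1$.

\section{Comparison geodesics}\label{sec model}

In this section we construct the null geodesics with which the generators of $\ucalH$ will be compared.

\subsection{Null hypersurfaces in Schwarzschild--de Sitter spacetime}\label{subsec sds}

In ingoing coordinates, the Schwarzschild--de Sitter metric is
\begin{align*}
-V\ed v^2+2\,\ed v\,\ed r+r^2g_{\mathbb S^2},
\qquad
V=1-\frac{2m}{r}-r^2,
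\qquad
0<m<\frac{1}{\sqrt{27}}.
\end{align*}
The positive roots $r_0<r_1$ of $V$ satisfy $r_0^2+r_0r_1+r_1^2=1$. On the null hypersurface $\{v=0,\ r_0\leq r\leq r_1\}$, the expansion $\tr\chi$ is a positive multiple of $V$. This hypersurface therefore satisfies the horizon conditions and attains equality in \eqref{eqn penrose}.

Now move the initial leaf along the horizon $r=r_0$ to a graph $v=f$, as in \cite{L2022}. The generators of the new null hypersurface, normalised to unit energy, have angular momentum $J=|\ed f|$ and satisfy $\dot r^2=1-J^2V/r^2$. If they reach $r=r_1$ without caustics, equality holds in \eqref{eqn penrose} again, although $\epsilon_1/\epsilon_0$ is in general no longer constant. Any proof of \eqref{eqn penrose} has to be sharp on all these hypersurfaces, and so we use their generators for comparison.

We need to enlarge this family in two ways. The gradient of $f$ will be replaced by an arbitrary vector field, and the ratio $z=\frac{r_1-r_0}{r_1+r_0}$ will be allowed to be complex. The imaginary part of $z$ corresponds to a NUT parameter. This interpretation is only a motivation, since the proof uses nothing but the explicit functions below.

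\subsection{The potential with a complex parameter}

Let $z\in\mathbb C$ with $|z|<1$. For $t\in[0,1]$ set
\begin{align*}
\varrho=1+(2t-1)z,
\quad
R=|\varrho|^2,
\quad
R_0=|1-z|^2,
\quad
R_1=|1+z|^2,
\quad
B=1-|z|^2.
\end{align*}
Denoting $t$-derivatives by subscripts, we define
\begin{align}
\begin{aligned}
&U=\frac{t(1-t)}{R^2}\Big(R+(1-t)R_0+tR_1+\frac{R_0R_1}{B}\Big),
&&
F=2\varrho_tU+\varrho U_t,
\\
&\kappa_0=1+\frac{R_1}{2B},
&&
\kappa_1=1+\frac{R_0}{2B}.
\end{aligned}
\label{eqn model}
\end{align}
For $0<z<1$ and $r=\frac12(r_0+r_1)\varrho$, the function $U$ is a constant multiple of $V/r^2$. Note that
\begin{align}
\kappa_0+\kappa_1=2+\frac{1+|z|^2}{1-|z|^2}.
\label{eqn kappa}
\end{align}
Let $U_*=U(t_*)$ be the maximum of $U$. We have $U_*\geq U(\frac12)\geq\frac12$.

\begin{lemma}\label{lem model}
The functions in \eqref{eqn model} have the following properties.
\begin{enumerate}[label=\alph*.]
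\item $\bar\varrho F_t+3\bar\varrho_tF=RU_{tt}+3R_tU_t+3R_{tt}U=-6$.
\item $\bar\varrho F=2\kappa_0$ at $t=0$, and $\bar\varrho F=-2\kappa_1$ at $t=1$.
\item $(U^{-1/2})_{tt}>0$ on $(0,1)$.
\item There is an absolute constant $C$ such that
\begin{align*}
|F|\leq CU_*,
\qquad
|F-F(t_*)|\leq CU_*\sqrt{1-U/U_*},
\qquad
\kappa_0+\kappa_1\leq CU_*.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The first equality in a is the definition of $F$, and the second is verified in appendix \ref{appen}. At the two ends $\bar\varrho F=RU_t$, which gives b. Since $|F|^2=2R_{tt}U^2+2R_tUU_t+RU_t^2$, property a implies
\begin{align*}
4RU^{5/2}(U^{-1/2})_{tt}=R(3U_t^2-2UU_{tt})=3|F|^2+12U>0.
\end{align*}
This is c. In particular $U$ is monotone on each side of $t_*$.

For d, use the variable $\xi$ with $\ed\xi=\ed t/|\varrho|$. We have $|R_t|\leq4|\varrho|$ and $0\leq R_{tt}\leq8$, so a gives
\begin{align*}
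|U_{\xi\xi}|=\big|6+3R_{tt}U+\tfrac52R_tU_t\big|\leq36U_*+10|U_\xi|.
\end{align*}
Integrate $2U_\xi U_{\xi\xi}$ from the maximum point. By the monotonicity of $U$,
\begin{align*}
U_\xi^2\leq2\big(36U_*+10\sup|U_\xi|\big)(U_*-U).
\end{align*}
This yields first $\sup|U_\xi|\leq24U_*$, and then $|\varrho U_t|^2=U_\xi^2\leq CU_*(U_*-U)$. As $F(t_*)=4zU_*$, the first two bounds follow. The third follows from the first and b.
\end{proof}

\subsection{Geodesics with angular momentum}

Let $J\geq0$ with $J^2U_*<1$. Define $t(\lambda)$ by
\begin{align*}
\dot t=\sqrt{1-J^2U(t)},
\qquad
t(0)=0,
\end{align*}
where the dot denotes $\partial_\lambda$. It reaches $t=1$ at
\begin{align*}
\lambda=a=\int_0^1(1-J^2U)^{-1/2}\,\ed t\geq1.
\end{align*}
The length $a$ is smooth in $(J^2,z)$ and increasing in $J$. It tends to $+\infty$ as $J^2U_*\to1$, because $U_*-U=O((t-t_*)^2)$. On $[0,a]$ we introduce
\begin{align*}
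A=\varrho\,\dot t,
\qquad
w=\frac{U}{\dot t^2},
\qquad
\sigma(\lambda)=\int_0^\lambda w,
\qquad
\sigma_1=\sigma(a),
\qquad
\mean{f}=\frac1{\sigma_1}\int_0^awf\,\ed\lambda.
\end{align*}
The weight $w$ vanishes to first order at both ends.

\begin{lemma}\label{lem geodesic}
The comparison geodesic has the following properties.
\begin{enumerate}[label=\alph*.]
\item $\dot A=2z-\frac12J^2F$ and $\partial_\lambda(wA)+w\dot A=F$.
\item At fixed $t$, we have $\partial\lambda/\partial(J^2)=\frac12\sigma$.
\item The function $p=w^{-1/2}$ satisfies $\ddot p>0$ on $(0,a)$.
\item If $a\geq2$, then $J^2U_*\geq\frac34$ and $\sigma_1\geq\frac34U_*a^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varrho_t=2z$, $\ddot t=-\frac12J^2U_t$ and $wA=U\varrho/\dot t$, and a follows by differentiation. Property b follows from $\lambda=\int_0^t(1-J^2U)^{-1/2}\ed t$. With $b=U^{-1/2}$ we have $p^2=b^2-J^2$ and $\dot t=p/b$. Hence $\dot p=b_t$ and $\ddot p=b_{tt}\dot t>0$. Finally, if $a\geq2$ then $\min\dot t\leq\frac12$, which means $J^2U_*\geq\frac34$. By Jensen's inequality,
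\begin{align*}
\frac{\sigma_1}{U_*}\geq J^2\sigma_1=\int_0^1\big(\dot t^{-3}-\dot t^{-1}\big)\ed t\geq a^3-a\geq\tfrac34a^3,
\end{align*}
which completes the proof of d.
\end{proof}

\section{Weighted variation formula}\label{sec variation}

In this section we refine the first inequality of \eqref{eqn LV} by inserting a weight and using the Damour equation.

Fix a null data set. Let $a>0$ be any smooth function on $\Sigma$, and let $W$ be any smooth $s$-dependent section of $T\Sigma_1$. Define the $1$-forms $Z$, $h$ and the function $\calR$ by
\begin{align}
\begin{aligned}
&Z'=\ed a+aW^\flat,
\qquad
Z_0=0,
\qquad
h=\ed\log a+\tfrac12W^\flat-a^{-1}\uchi Z,
\\
&\calR=a|\eta-h|^2+\frac a2\nu-(j,Z)+\frac{|Z|^2}{2a}\calE.
\end{aligned}
\label{eqn remainder}
\end{align}
By \eqref{eqn dec} we have $\calR\geq0$.

\begin{proposition}\label{pro variation}
With the above notations,
\begin{align}
\begin{aligned}
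\int_\Sigma a\Phi+\int_0^1\!\!\int_\Sigma\calR\,\epsilon\,\ed s
&=\int_\Sigma aK_1\epsilon_1
+\int_{\Sigma_1}\Big\{(\ed\log a-\eta,Z)-\frac{\theta}{2a}|Z|^2\Big\}\epsilon
\\
&\quad+\int_0^1\!\!\int_\Sigma\Big\{2[\nabla(aW),E]+Z\wedge\im(\bar WE')+a\big(\tfrac14|W|^2-3\big)\epsilon\Big\}\ed s.
\end{aligned}
\label{eqn variation}
\end{align}
\end{proposition}

\begin{proof}
After integrating $a\Div\eta$ by parts, the left side is the integral over $[0,1]\times\Sigma$ of
\begin{align*}
\Big\{aK-3a+(\eta,\ed a)-2a(\eta,h)+a|h|^2-(j,Z)+\frac{|Z|^2}{2a}\calE\Big\}\epsilon.
\end{align*}
We transform it in three steps.
\begin{enumerate}[label=\alph*.]
\item \emph{The torsion.} By \eqref{eqn damour} and \eqref{eqn cartan},
\begin{align*}
-(j,Z)\epsilon=-\big((\eta,Z)\epsilon\big)'+(\eta,Z'-2\uchi Z)\epsilon-\varpi'\wedge Z.
\end{align*}
Since $\ed a+Z'-2\uchi Z=2ah$, the torsion survives only in the total derivative.

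\item \emph{The quadratic terms.} Equation \eqref{eqn ray} says $\theta'+\theta^2=2\det\uchi-\calE$. Together with $\uchi^2=\theta\uchi-(\det\uchi)\,\mathrm{id}$, it gives
\begin{align*}
-\tfrac12\big(\theta|Z|^2\epsilon\big)'&=\big\{|\uchi Z|^2+\tfrac12\calE|Z|^2-\theta(Z',Z)\big\}\epsilon.
\end{align*}
We also have
\begin{align*}
\big((\ed a,Z)\epsilon\big)'&=\big\{(\ed a,Z')-2\uchi(\ed a,Z)+\theta(\ed a,Z)\big\}\epsilon.
\end{align*}
Expanding $|h|^2$ and subtracting these two identities, we obtain
\begin{align*}
\Big\{a|h|^2+\frac{|Z|^2}{2a}\calE\Big\}\epsilon
=\frac1a\Big(\big\{(\ed a,Z)-\tfrac12\theta|Z|^2\big\}\epsilon\Big)'
+\frac a4|W|^2\epsilon+(\theta\gamma-\uchi)(W^\flat,Z)\epsilon.
\end{align*}
The last term equals $Z\wedge\im(\bar WE')$, as one sees in a frame in which $W$ is real.

\item \emph{The curvature.} The $1$-form $\beta=\varpi-\varpi_1$ is globally defined and vanishes at $s=1$, while $Z$ vanishes at $s=0$. Since $K\epsilon=K_1\epsilon_1-\ed\beta$,
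\begin{align*}
\int_0^1\!\!\int_\Sigma\big(aK\epsilon-\varpi'\wedge Z\big)\ed s-\int_\Sigma aK_1\epsilon_1
=\int_0^1\!\!\int_\Sigma\big(\ed a\wedge\beta+\beta\wedge Z'\big)\ed s
=\int_0^1\!\!\int_\Sigma\beta\wedge aW^\flat\,\ed s.
\end{align*}
By \eqref{eqn cartan}, $\ed\im(a\bar WE)=2[\nabla(aW),E]-\beta\wedge aW^\flat$. Thus we may replace the last integrand by $2[\nabla(aW),E]$.
\end{enumerate}
Adding the three contributions proves the proposition.
\end{proof}

\section{Comparison along a generator}\label{sec comparison}

In this section we fix a point $x\in\Sigma$ and compare the generator through $x$ with a geodesic from section \ref{sec model}. No derivative along $\Sigma$ is taken here.

\subsection{The deviation form}

Let $|z|<1$ and let $X\in T_x\Sigma_1$ be such that $J=|X|$ satisfies $J^2U_*<1$. Parameterise the generator by $\lambda=as\in[0,a]$, where $a$ is the length of the comparison geodesic. Set $\tilde\calE=a^{-2}\calE$. Let $D$ be an arbitrary $T_x\Sigma_1$-valued covector and $N_1$ an arbitrary real covector at $x$. Later $D$ will be $\nabla X$. Define
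\begin{align}
\begin{aligned}
&W=FX,
&&
Y=\int_0^\lambda W^\flat,
&&
\tilde Z=Y+\sigma\re(\bar XD),
\\
&\omega=\bar A\dot E-\dot{\bar A}E,
&&
N=N_1+\int_\lambda^a\im(\dot{\bar W}E),
&&
P=\omega+iXN-D.
\end{aligned}
\label{eqn deviation}
\end{align}
We call $P$ the deviation form. Lemma \ref{lem geodesic}.a gives
\begin{align}
w\omega=\partial_\lambda(w\bar AE)-\bar FE.
\label{eqn wronskian}
\end{align}
Integrating, we find
\begin{align}
\sigma_1\mean\omega=-\int_0^a\bar FE\,\ed\lambda,
\qquad
\sigma_1\re(\bar X\mean\omega)=-Y_1,
\qquad
\sigma_1\re(\bar X\mean P)=-\tilde Z_1.
\label{eqn means}
\end{align}
The same lemma gives $\ddot A=-\frac12J^2\dot F$, hence $iX\dot N=\ddot{\bar A}E+\frac12\dot FX^2\bar E$. Using \eqref{eqn jacobi}, we obtain the propagation equation
\begin{align}
\dot P=\bar A\ddot E+\tfrac12\dot FX^2\bar E=-\tfrac12\tilde\calE\bar AE+(\text{a complex multiple of }\bar E).
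\label{eqn propagation}
\end{align}
Finally we introduce the $2$-form
\begin{align}
\calS=\kappa_0\epsilon_0+\kappa_1\epsilon_1+\int_0^aw\Big\{\tfrac12\tilde\calE|A|^2\epsilon-\big[P-\mean P,P-\mean P\big]\Big\}\ed\lambda.
\label{eqn S}
\end{align}
It depends on $(x,X,z)$, but not on $D$ or $N_1$.

\begin{lemma}\label{lem identity}
For all $D$ and $N_1$,
\begin{align}
\begin{aligned}
&\int_0^a\Big\{2[D,\bar FE]-\tilde Z\wedge\im(\dot{\bar W}E)-\big(\tfrac34|W|^2+3\big)\epsilon\Big\}\ed\lambda
\\
&\qquad=\sigma_1[\mean P,\mean P]-\sigma_1[D,D]+\tilde Z_1\wedge N_1-\calS.
\end{aligned}
\label{eqn identity}
\end{align}
\end{lemma}

\begin{proof}
Since $N$ is real,
\begin{align*}
[P,P]=[\omega,\omega]-2[\omega,D]+[D,D]+\re\big(\bar X(\omega-D)\big)\wedge N.
\end{align*}
We integrate each term against $w\,\ed\lambda$, using \eqref{eqn algebra} and \eqref{eqn wronskian}.
\begin{enumerate}[label=\alph*.]
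\item We have $\int w[\omega,\omega]=-\int[w\bar AE,\dot\omega]-\int[\bar FE,\omega]$. By \eqref{eqn jacobi},
\begin{align*}
-[w\bar AE,\dot\omega]&=\tfrac12w\tilde\calE|A|^2\epsilon+w\re(\bar A\ddot A)\epsilon,
\\
-[\bar FE,\omega]&=-\tfrac12\re(F\bar A)\dot\epsilon+\re(F\dot{\bar A})\epsilon.
\end{align*}
Integrate the term with $\dot\epsilon$ by parts. As $\dot t=1$ at both ends, lemma \ref{lem model}.b gives
\begin{align*}
\int_0^aw[\omega,\omega]
=\kappa_0\epsilon_0+\kappa_1\epsilon_1+\int_0^a\Big\{\tfrac12w\tilde\calE|A|^2+\re\big(w\bar A\ddot A+\tfrac12\bar A\dot F+\tfrac32F\dot{\bar A}\big)\Big\}\epsilon.
\end{align*}

\item By \eqref{eqn means}, $\int_0^aw\big(-2[\omega,D]+[D,D]\big)=\int_0^a2[D,\bar FE]+\sigma_1[D,D]$.

\item We have $w\re(\bar X(\omega-D))=\partial_\lambda\big(\re(w\bar A\bar XE)-\tilde Z\big)$. Integration by parts gives
\begin{align*}
\int_0^aw\re\big(\bar X(\omega-D)\big)\wedge N
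=-\tilde Z_1\wedge N_1+\int_0^a\Big\{J^2w\re(\bar A\dot F)\epsilon-\tilde Z\wedge\im(\dot{\bar W}E)\Big\}.
\end{align*}
\end{enumerate}
Now use $\ddot A=-\frac12J^2\dot F$, $1+J^2w=\dot t^{-2}$ and $\dot A=\varrho_t-\frac12J^2F$. By lemma \ref{lem model}.a,
\begin{align*}
w\bar A\ddot A+\tfrac12\bar A\dot F+\tfrac32F\dot{\bar A}+J^2w\bar A\dot F
=\tfrac12\big(\bar\varrho F_t+3\bar\varrho_tF\big)-\tfrac34J^2|F|^2
=-3-\tfrac34|W|^2.
\end{align*}
Adding a, b, c and using $\int w[P,P]=\sigma_1[\mean P,\mean P]+\int w[P-\mean P,P-\mean P]$, we obtain \eqref{eqn identity}.
\end{proof}

\subsection{The comparison inequality}

The pairing $[\cdot,\cdot]$ is indefinite. Nevertheless the integral in \eqref{eqn S} has a sign, because the generators have no focal points.

\begin{proposition}\label{pro comparison}
We have $\calS\geq\kappa_0\epsilon_0+\kappa_1\epsilon_1$. If equality holds, then $P$ is constant and $\calE=0$ along the generator.
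\end{proposition}

\begin{proof}
Identify $2$-forms at $x$ with numbers by dividing by $\epsilon_1$. Set $y=\sqrt\epsilon$, $e=E/y$ and $\tilde\varsigma=\varsigma/a$. Equations \eqref{eqn ray} and \eqref{eqn jacobi} give
\begin{align*}
\dot e=\tilde\varsigma\bar e,
\qquad
\ddot y=-\big(|\tilde\varsigma|^2+\tfrac12\tilde\calE\big)y.
\end{align*}
Recall that $p=w^{-1/2}$. Let $u$ be a smooth complex function vanishing to second order at both ends of $[0,a]$, and put $\phi=pu$. Integration by parts gives
\begin{align*}
\int_0^ap^2|\dot u|^2
=\int_0^a\Big\{|\dot\phi|^2+\frac{\ddot p}{p}|\phi|^2\Big\}
=\int_0^a\Big\{y^2\big|\partial_\lambda(\phi/y)\big|^2+\Big(\frac{\ddot p}{p}-\frac{\ddot y}{y}\Big)|\phi|^2\Big\}.
\end{align*}
The boundary terms vanish, since $p\dot p=O(\lambda^{-2})$ and $|u|^2=O(\lambda^4)$ near $0$, and likewise near $a$. Therefore
\begin{align}
\int_0^ap^2\big(|\dot u|^2-|\tilde\varsigma|^2|u|^2\big)\geq\int_0^a\big(p\ddot p+\tfrac12\tilde\calE p^2\big)|u|^2.
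\label{eqn hardy}
\end{align}

The form $Q=\int_0^\lambda w(P-\mean P)$ vanishes to second order at both ends. Decompose it as $Q=ue+v\bar e$, and consider the symmetric bilinear form $\calB(Q_1,Q_2)=\int_0^ap^2[\dot Q_1,\dot Q_2]$. By \eqref{eqn algebra},
\begin{align*}
\calB(ue,ue)=\int_0^ap^2\big(|\dot u|^2-|\tilde\varsigma|^2|u|^2\big),
\qquad
\calB(v\bar e,v\bar e)=-\int_0^ap^2\big(|\dot v|^2-|\tilde\varsigma|^2|v|^2\big).
\end{align*}
Since $p^2\dot Q=P-\mean P$, the propagation equation \eqref{eqn propagation} gives
\begin{align*}
\calB(Q,ue)=-\int_0^a[\dot P,ue]=\int_0^a\tfrac12\tilde\calE\,y\re(Au).
\end{align*}
Expanding $\calB(Q-ue,Q-ue)$ and applying \eqref{eqn hardy} to $u$ and $v$, we conclude that
\begin{align*}
\int_0^aw\big[P-\mean P,P-\mean P\big]
&=\calB(Q,Q)=\calB(v\bar e,v\bar e)+2\calB(Q,ue)-\calB(ue,ue)
\\
&\leq\int_0^a\tfrac12\tilde\calE\big(2y|A||u|-p^2|u|^2\big)-\int_0^ap\ddot p\big(|u|^2+|v|^2\big)
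\\
&\leq\int_0^a\tfrac12w\tilde\calE|A|^2\epsilon-\int_0^ap\ddot p\big(|u|^2+|v|^2\big).
\end{align*}
As $\ddot p>0$, this proves the inequality. Equality forces $Q=0$. Then $P$ is constant, and $\calE=0$ by \eqref{eqn propagation}.
\end{proof}

\subsection{Estimate near the boundary of the parameter disc}

We need a stronger lower bound as $|z|\to1$, which grows with the length $a$. By a compact family of null data sets, we mean a family which is compact in the $C^\infty$ topology.

\begin{lemma}\label{lem boundary}
For every compact family of null data sets there is $c>0$ such that
\begin{align*}
\calS\geq c(\kappa_0+\kappa_1)\,a\,\epsilon_1
\end{align*}
for all $x$, all $z$ with $\frac12\leq|z|<1$, and all $X$ with $|X|^2U_*<1$.
\end{lemma}

\begin{proof}
The constants $c$ and $C$ below depend only on the family. Suppose first that $a\geq2$. In lemma \ref{lem identity} choose $D=\mean\omega$, and choose $N_1$ such that $\mean N=0$. Then $\mean P=0$, and $\tilde Z=Y-\sigma\sigma_1^{-1}Y_1$ vanishes at both ends. With \eqref{eqn means}, the identity becomes
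\begin{align}
\calS=\sigma_1[\mean\omega,\mean\omega]+\int_0^a\big(\tfrac34|W|^2+3\big)\epsilon\,\ed\lambda+\int_0^a\tilde Z\wedge\im(\dot{\bar W}E)\,\ed\lambda.
\label{eqn S explicit}
\end{align}
Let $W_*=F(t_*)X=4zU_*X$. Since $1-U/U_*\leq\dot t^2$, lemmas \ref{lem model}.d and \ref{lem geodesic}.d give
\begin{align*}
|W|\leq C\sqrt{U_*},
\qquad
|W-W_*|\leq C\sqrt{U_*}\,\dot t,
\qquad
|W_*|^2\geq3U_*,
\qquad
\sigma_1\geq\tfrac34U_*a^3.
\end{align*}
Note also that $\dot t\leq1$ and $\int_0^a\dot t\,\ed\lambda=1$. We estimate the three terms of \eqref{eqn S explicit}.
\begin{enumerate}[label=\alph*.]
\item By \eqref{eqn means}, the first term has size at most $Ca^2U_*^2/\sigma_1\leq CU_*$.

\item Since $|W|^2\geq\frac12|W_*|^2-|W-W_*|^2$, the second term is at least $U_*(ca-C)\epsilon_1$.

\item In the third term, write $\dot W=\partial_\lambda(W-W_*)$ and integrate by parts. We have
\begin{align*}
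|\tilde Z|\leq Ca\sqrt{U_*},
\qquad
|\partial_\lambda\tilde Z|\leq C\sqrt{U_*}\Big(1+\frac{aw}{\sigma_1}\Big),
\qquad
|\dot E|\leq\frac Ca.
\end{align*}
Thus the term has size at most $CU_*\big(1+a\sigma_1^{-1}\int_0^1w\,\ed t\big)$. By H\"older's inequality,
\begin{align*}
\int_0^1w\,\ed t\leq\Big(\int_0^1U\dot t^{-3}\ed t\Big)^{2/3}\Big(\int_0^1U\ed t\Big)^{1/3}\leq\sigma_1^{2/3}U_*^{1/3}.
\end{align*}
Hence the third term has size at most $CU_*$.
\end{enumerate}
Altogether $\calS\geq U_*(ca-C)\epsilon_1$. Since $\kappa_0+\kappa_1\leq CU_*$, the lemma holds when $a$ exceeds a constant $a_*$ depending only on the family. For $a\leq a_*$ it follows from proposition \ref{pro comparison}.
\end{proof}

\section{The deformation equation}\label{sec equation}

We now let the angular momentum vary from one generator to another, and derive the equation which it should satisfy.

\subsection{The integrated identity}

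Fix $|z|<1$, and let $X$ be a smooth vector field on $\Sigma_1$ with $|X|^2U_*<1$. At each point we apply section \ref{sec comparison} with
\begin{align}
D=\nabla X,
\qquad
N_1=*\big(\eta+a^{-1}Y-W^\flat\big)\big|_{s=1}.
\label{eqn choice}
\end{align}
The resulting $a$ and $W$ are smooth, because the comparison geodesic depends smoothly on $J^2$. Let $Z$ and $\calR$ be given by \eqref{eqn remainder} for this choice of $a$ and $W$.

\begin{proposition}\label{pro integrated}
We have $Z_1=-\sigma_1\re(\bar X\mean P)$, and
\begin{align}
\int_\Sigma(a\Phi+\calS)+\int_0^1\!\!\int_\Sigma\calR\,\epsilon\,\ed s
=4\pi+\int_{\Sigma_1}\Big\{\sigma_1[\mean P,\mean P]+\frac1a\Big(1-\frac\theta2\Big)|Z|^2\epsilon\Big\}.
\label{eqn integrated}
\end{align}
\end{proposition}

\begin{proof}
By definition $Z=s\,\ed a+Y$. Differentiate $\lambda(t,J^2)=as$ along $\Sigma$ at fixed $s$. By lemma \ref{lem geodesic}.b,
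\begin{align*}
\ed a=\sigma_1\re(\bar X\nabla X),
\qquad
\ed t=\dot t\,\big(s\,\ed a-\sigma\re(\bar X\nabla X)\big)=\dot t\,(Z-\tilde Z).
\end{align*}
In particular $Z_1=\tilde Z_1$, and the first claim follows from \eqref{eqn means}. Moreover
\begin{align*}
a^{-1}\nabla(aW)=W\ed\log a+F\nabla X+\dot W(Z-\tilde Z),
\qquad
\dot Z=\ed\log a+W^\flat.
\end{align*}
Write the last integral of \eqref{eqn variation} in the variable $\lambda$. By these formulae its integrand is
\begin{align*}
\partial_\lambda\big(Z\wedge\im(\bar WE)\big)+2[\nabla X,\bar FE]-\tilde Z\wedge\im(\dot{\bar W}E)-\big(\tfrac34|W|^2+3\big)\epsilon.
\end{align*}
By lemma \ref{lem identity} and \eqref{eqn choice}, the integral of this expression over $[0,a]$ is
\begin{align*}
\sigma_1[\mean P,\mean P]-\sigma_1[\nabla X,\nabla X]-\calS+(\eta_1+a^{-1}Y_1,Z_1)\epsilon_1.
\end{align*}
Since $\ed a+Y_1=Z_1$, the last term combines with the boundary integrand of \eqref{eqn variation} to give $a^{-1}(1-\frac12\theta_1)|Z_1|^2\epsilon_1$.

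It remains to treat the curvature term. The $1$-form $\frac{a-1}{J^2}\im(\bar X\nabla X)$ is smooth on $\Sigma$, because $a$ is smooth in $J^2$ and equals $1$ at $J=0$. Where $X\neq0$, choose the frame with $X=J$. Then this form is $(a-1)\varpi_1$, and its differential is
\begin{align*}
\ed a\wedge\varpi_1-(a-1)K_1\epsilon_1=\sigma_1[\nabla X,\nabla X]-(a-1)K_1\epsilon_1.
\end{align*}
The same formula for the differential holds trivially in the interior of $\{X=0\}$, and hence everywhere by continuity. The theorems of Stokes and Gauss--Bonnet now give
\begin{align*}
\int_\Sigma\big(aK_1\epsilon_1-\sigma_1[\nabla X,\nabla X]\big)=4\pi,
\end{align*}
which completes the proof.
\end{proof}

\subsection{Choice of the deformation}

We shall choose $X$ and $z$ to make the integrand on the right side of \eqref{eqn integrated} nonpositive. Every $T\Sigma_1$-valued $1$-form decomposes as $\psi=\psi^+E_1+\psi^-\bar E_1$, where $E_1$ is the value of $E$ at $s=1$ and $\psi^+$ is a complex function on $\Sigma$. For a vector field $X$ on $\Sigma_1$, put
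\begin{align*}
\calD X=(\nabla X)^+=\tfrac12(\Div X+i\curl X).
\end{align*}

Fix a constant $k\geq1$ with $k\geq1-\frac12\theta_1$ on $\Sigma$. The map $X\mapsto\tilde X=a^kX$ is a diffeomorphism from the disc $\{|X|^2U_*<1\}$ onto $T_x\Sigma_1$, and it depends smoothly on $z$. We take $\tilde X$ as the unknown, and define the smooth function
\begin{align}
\calG(x,\tilde X,z)=a^k\big(\mean\omega+iX\mean N-ka^{-1}XY_1\big)^+,
\label{eqn G}
\end{align}
with $N_1$ as in \eqref{eqn choice}. It involves no derivative of $\tilde X$.

\begin{definition}\label{def equation}
The deformation equation, for a vector field $\tilde X$ on $\Sigma_1$ and a number $z$ with $|z|<1$, is
\begin{align}
\calD\tilde X=\calG(x,\tilde X,z).
\label{eqn deformation}
\end{align}
\end{definition}

\begin{proposition}\label{pro inequality}
If $(\tilde X,z)$ is a smooth solution of \eqref{eqn deformation}, then
\begin{align}
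\int_\Sigma(a\Phi+\calS)\leq4\pi.
\label{eqn basic}
\end{align}
If equality holds, then $\calR$, $\mean P$ and $Z_1$ vanish identically.
\end{proposition}

\begin{proof}
By \eqref{eqn means} and $\ed a=\sigma_1\re(\bar X\nabla X)$,
\begin{align*}
\calG-\calD\tilde X=a^k\Big(\mean P+\frac{k\sigma_1}{a}X\re(\bar X\mean P)\Big)^+.
\end{align*}
At a given point choose the frame with $X=J$, and set $\ell=1+kJ^2\sigma_1/a$. The equation says that
\begin{align*}
\ell\re\mean P+i\im\mean P=\beta\bar E_1
\end{align*}
for some $\beta\in\mathbb C$. Hence $|\beta|=\ell\,|\re\mean P|$ and $\ell[\mean P,\mean P]=-|\beta|^2\epsilon_1$. Since $Z_1=-\sigma_1J\re\mean P$, the integrand on the right side of \eqref{eqn integrated} equals
\begin{align*}
\sigma_1\Big\{-\ell+\Big(1-\frac{\theta_1}2\Big)\frac{J^2\sigma_1}{a}\Big\}|\re\mean P|^2\epsilon_1
\leq-\sigma_1|\re\mean P|^2\epsilon_1.
\end{align*}
This proves \eqref{eqn basic}. Equality requires $\calR=0$ and $\beta=0$, and the latter gives $\mean P=0$ and $Z_1=0$.
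\end{proof}

\section{Solution of the deformation equation}\label{sec solution}

In this section we solve \eqref{eqn deformation} for every null data set on the sphere, by a degree argument.

The operator $\calD$ is elliptic and complex linear. On the round sphere of curvature $3$ it is diagonalised by the spherical harmonics $\mathrm Y_l$, namely
\begin{align*}
\calD(\nabla\mathrm Y_l)=-\tfrac32l(l+1)\mathrm Y_l,
\end{align*}
so only the mode $l=0$ is missing from its image. The sphere carries no harmonic $1$-forms. Thus for any metric and any $1<q<\infty$, Hodge theory shows that $\calD$ is an isomorphism from the $\mathrm W^{1,q}$ vector fields onto the complex $L^q$ functions of mean zero. The missing complex dimension is the reason for taking $z$ complex.

Let $\Pi$ denote the mean value on $\Sigma_1$. For continuous $\tilde X$ define
\begin{align*}
\Psi(\tilde X,z)=\big(\tilde X-\calD^{-1}(\calG-\Pi\calG),\ \Pi\calG\big).
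\end{align*}
On bounded sets with $|z|\leq z_*<1$, this is a compact perturbation of the identity of $C^0(T\Sigma)\times\mathbb C$. By elliptic regularity, its zeros are exactly the smooth solutions of \eqref{eqn deformation}.

\subsection{Explicit calculation at the Nariai data}

The Nariai data set is the one in which $\gamma$ is round of curvature $3$ and independent of $s$, while $\eta=0$ and $\nu=0$. It has $\Phi=0$ and $|\Sigma_0|=|\Sigma_1|=\frac{4\pi}3$.

\begin{lemma}\label{lem nariai}
For the Nariai data set, $(0,0)$ is the only zero of $\Psi$, and its index is $-1$.
\end{lemma}

\begin{proof}
At a zero of $\Psi$, propositions \ref{pro comparison} and \ref{pro inequality} give $\kappa_0+\kappa_1\leq3$. By \eqref{eqn kappa} this forces $z=0$ and equality in \eqref{eqn basic}. Hence $Z_1=\ed a+Y_1=0$. For $z=0$ we have $U=3t(1-t)$ and $F=3(1-2t)$, so $\int_0^aF\ed\lambda=0$ by the symmetry $t\mapsto1-t$. As $E$ does not depend on $s$, we get $Y_1=0$. Thus $a$ is constant, and so is $|X|$. Every vector field on the sphere has a zero, hence $X=0$.

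For general $z$ we have $\omega=-\dot{\bar A}E=-(2\bar z-\frac12J^2\bar F)E$, while $N$ and $Y$ are $O(|X|)$. Therefore, near $(0,0)$,
\begin{align*}
\Psi(\tilde X,z)=(\tilde X,-2\bar z)+O\big(\Vert\tilde X\Vert_{C^0}^2\big).
\end{align*}
This zero is nondegenerate and has index $-1$.
\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{lem apriori}
Given a compact family of null data sets, fix one constant $k$ admissible for all of them. Then there are $z_*<1$ and $C_*$ such that every solution of \eqref{eqn deformation} satisfies $|z|<z_*$ and $\Vert\tilde X\Vert_{C^0}<C_*$.
\end{lemma}

\begin{proof}
We proceed in three steps.
\begin{enumerate}[label=\alph*.]
\item \emph{Bound for $z$.} On the family we have $\Phi\geq-C\epsilon_1$. If $|z|\geq\frac12$, then lemma \ref{lem boundary} and \eqref{eqn basic} give
\begin{align*}
\big(c(\kappa_0+\kappa_1)-C\big)\int_\Sigma a\,\epsilon_1\leq4\pi.
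\end{align*}
Since $a\geq1$, this bounds $\kappa_0+\kappa_1$. By \eqref{eqn kappa}, $|z|<z_*$ for some $z_*<1$.

\item \emph{Linear growth of $\calG$.} For $|z|\leq z_*$, the quantities $U_*$, $F$, $F_t$ and $J$ are uniformly bounded. Lemma \ref{lem geodesic}.d and $\sigma_1\geq\int_0^1U\ed t$ give $\sigma_1\geq ca$. Thus $\mean\omega$ is bounded by \eqref{eqn means}. Clearly $a^{-1}Y_1$ is bounded. So is $N$, because $\int_0^a|\dot W|\ed\lambda=J\int_0^1|F_t|\ed t$. Finally $J$ is bounded from below when $a\geq2$. Hence
\begin{align*}
|\calG(x,\tilde X,z)|\leq Ca^k\leq C(1+|\tilde X|).
\end{align*}

\item \emph{Bound for $\tilde X$.} Suppose that there are solutions with $\Vert\tilde X_n\Vert_{C^0}\to\infty$. We may assume that the data sets converge. By b, the fields $\tilde X_n/\Vert\tilde X_n\Vert_{C^0}$ are bounded in $\mathrm W^{1,4}$. A subsequence converges uniformly, and weakly in $\mathrm W^{1,4}$, to a field $X_\infty\not\equiv0$ with $|\calD X_\infty|\leq C|X_\infty|$ almost everywhere.

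Then $\calD X_\infty=\alpha(X_\infty)$ for a bounded $(1,0)$-form $\alpha$. The sphere has no holomorphic $1$-forms, so $\alpha=\partial f$ for a complex function $f\in\mathrm W^{1,4}$. It follows that $\calD(\exp(-f)X_\infty)=0$. Since $\calD$ is injective, $X_\infty=0$.
\end{enumerate}
This contradiction proves the lemma.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm existence}
For every null data set on the sphere, and every sufficiently large $k$, the deformation equation \eqref{eqn deformation} has a smooth solution $(\tilde X,z)$.
\end{theorem}

\begin{proof}
We join the given data set to the Nariai data set by a path of null data sets. First evaluate $(\gamma,\eta,\nu)$ at $1-\tau+\tau s$, and let $\tau$ decrease from $1$ to $0$. This multiplies $\calE$ by $\tau^2$ and $j$ by $\tau$, so the condition $|j|^2\leq\calE\nu$ is preserved. At $\tau=0$ the data are independent of $s$. All $s$-independent data with $\nu\geq0$ are null data sets, since they have $\calE=0$ and $j=0$. We may therefore continue by linear interpolation to the Nariai data set. The flux need not stay nonnegative along this path, but lemma \ref{lem apriori} does not require it to.

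Let $k$ be admissible for the whole path. The maps $\Psi$ form a compact homotopy, and by lemma \ref{lem apriori} all their zeros lie in the open set $\{\Vert\tilde X\Vert_{C^0}<C_*,\ |z|<z_*\}$. The Leray--Schauder degree \cite{LS1934} of $\Psi$ on this set is thus constant along the path. By lemma \ref{lem nariai} it equals $-1$. Hence $\Psi$ has a zero for the given data set.
\end{proof}

\section{Penrose inequality between the two horizons}\label{sec main}

We now combine the previous sections to prove the main results.

\subsection{The inequality}

\begin{theorem}\label{thm main}
Let $(M,g)$ be a smooth time-oriented $4$-dimensional Lorentzian manifold, let $\Lambda>0$, and suppose that $T=G+\Lambda g$ satisfies the dominant energy condition. Let $\ucalH\cong[0,1]\times\Sigma$ be a smooth null hypersurface whose generators run from $\Sigma_0$ to $\Sigma_1$, where $\Sigma$ is a closed connected oriented surface. If $\tr\chi\leq0$ on $\Sigma_0$ and $\tr\chi\geq0$ on $\Sigma_1$, then $\Sigma$ is a sphere and
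\begin{align*}
|\Sigma_0|+|\Sigma_1|+\sqrt{|\Sigma_0||\Sigma_1|}\leq\frac{12\pi}{\Lambda}.
\end{align*}
\end{theorem}

\begin{proof}
Rescale to $\Lambda=3$. The null data set induced on $\ucalH$ has $\Phi\geq0$, and $\Sigma$ is a sphere by \eqref{eqn LV}. Let $(\tilde X,z)$ be a solution given by theorem \ref{thm existence}. By propositions \ref{pro inequality} and \ref{pro comparison},
\begin{align}
\begin{aligned}
4\pi&\geq\int_\Sigma(a\Phi+\calS)\geq\kappa_0|\Sigma_0|+\kappa_1|\Sigma_1|
\\
&=|\Sigma_0|+|\Sigma_1|+\frac{|1+z|^2|\Sigma_0|+|1-z|^2|\Sigma_1|}{2(1-|z|^2)}
\\
&\geq|\Sigma_0|+|\Sigma_1|+\frac{|1-z^2|}{1-|z|^2}\sqrt{|\Sigma_0||\Sigma_1|}.
\end{aligned}
\label{eqn chain}
\end{align}
Since $|1-z^2|\geq1-|z|^2$, the theorem follows.
\end{proof}

By subsection \ref{subsec sds}, equality is attained for every value of $|\Sigma_0|/|\Sigma_1|$ in $(0,1)$.

\subsection{The case of equality}

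\begin{theorem}\label{thm equality}
Suppose that equality holds in theorem \ref{thm main}. Then $\tr\chi=0$ on $\Sigma_0$ and $\Sigma_1$, the $1$-form $T(\uL,\cdot)$ vanishes along $\ucalH$, and both $\Sigma_0$ and $\Sigma_1$ have constant Gauss curvature.
\end{theorem}

\begin{proof}
All inequalities in \eqref{eqn chain} are equalities, and $|1-z^2|=1-|z|^2$. Thus $z$ is real and $\Phi=0$. By \eqref{eqn cross} and the horizon conditions, $\tr\chi=0$ at both ends. Propositions \ref{pro comparison} and \ref{pro inequality} give $P=0$, $\calE=0$, $\calR=0$ and $Z_1=0$. Then $j=0$ by \eqref{eqn dec}, and $\calR=0$ gives $\nu=0$ and $\eta=h$. In particular $T(\uL,\cdot)=0$.

We compute the curvature of $\Sigma_1$. In the next three displays everything is evaluated at $s=1$, where $\varrho$, $F$ and $F_t$ are real constants. Write $\tilde\chi=\uchi/a$ and $\tilde\theta=\theta/a$. From $Z_1=0$ and $\eta=h$ we get $\eta+a^{-1}Y=\frac12W^\flat$, so $N_1=-\frac12F\im(\bar XE)$. The equation $P=0$ becomes
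\begin{align}
\nabla X=\varrho\tilde\chi-\varrho_t\gamma+\tfrac12F\,X\otimes X.
\label{eqn rigid 1}
\end{align}
In particular $\nabla X$ is symmetric. Differentiating $\eta=h$ in $s$, we get $\eta'=\frac a2(F_tX-F\tilde\chi X)-\tilde\chi\,\ed a$. Then \eqref{eqn damour} with $j=0$ gives
\begin{align}
\Div\tilde\chi-\ed\tilde\theta=-\tfrac12F_tX-\tfrac12F(\tilde\theta X-\tilde\chi X).
\label{eqn rigid 2}
\end{align}
Apply the operator $\Div-\ed\tr$ to \eqref{eqn rigid 1}. It sends $\nabla X$ to $KX$. It sends $X\otimes X$ to $(\Div X)X-\nabla_XX$, which equals $\varrho(\tilde\theta X-\tilde\chi X)-\varrho_tX$ by \eqref{eqn rigid 1}. Using \eqref{eqn rigid 2} and lemma \ref{lem model}, we obtain
\begin{align*}
KX=-\tfrac12(\varrho F_t+\varrho_tF)X=(3+\varrho_tF)X=(1+q+q^2)X,
\qquad
q=\frac{1-z}{1+z}.
\end{align*}
Hence $K_1=1+q+q^2$ wherever $X\neq0$.

In the interior of $\{X=0\}$ we have $a=1$, $t=s$ and $\eta=0$. There $P=0$ reads $\varrho E'=\varrho_tE$. Thus $\gamma=(1+z)^{-2}\varrho^2\gamma_1$, and $K\epsilon$ is independent of $s$. Now $\Phi=0$ gives
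\begin{align*}
K_1=\frac{3}{(1+z)^2}\int_0^1\varrho^2\,\ed s=1+q+q^2.
\end{align*}
By continuity $K_1$ is constant on $\Sigma_1$. Exchanging the two ends gives the same conclusion for $\Sigma_0$.
\end{proof}

\section{Outlook}\label{sec outlook}

We close with two questions which this paper does not answer.

First, theorem \ref{thm main} requires the null hypersurface to be smooth between the two horizons. The absence of focal points is used in \eqref{eqn hardy}. We have not treated horizons joined only by a spacelike hypersurface, or the event horizons considered in \cite{MKNI1998}.

Second, we have not included electric charge. The special form of the potential enters through lemma \ref{lem model}.a, which closes the identity \eqref{eqn identity}, and through lemma \ref{lem model}.c, which gives it a sign. It would be interesting to know whether the Reissner--Nordstr\"om--de Sitter potential has corresponding properties once the Maxwell field is included.

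\appendix
\section{Derivation of the equation for \texorpdfstring{$U$}{U}}\label{appen}

We verify the second equality of lemma \ref{lem model}.a. Write
\begin{align*}
H=R^2U=t(1-t)S,
\qquad
S=R+(1-t)R_0+tR_1+\frac{R_0R_1}{B},
\end{align*}
and note that $R=(1-t)^2R_0+2t(1-t)B+t^2R_1$. Direct differentiation gives
\begin{align*}
R^2\big(RU_{tt}+3R_tU_t+3R_{tt}U\big)=RH_{tt}-R_tH_t+R_{tt}H.
\end{align*}
We show that the right side equals $-6R^2$.
\begin{enumerate}[label=\alph*.]
\item As $R$ is quadratic, the derivative of the right side is $RH_{ttt}$. Since $R_t=R_1-R_0+(t-\frac12)R_{tt}$,
\begin{align*}
H_{ttt}=-6(R_t+R_1-R_0)+3(1-2t)R_{tt}=-12R_t.
\end{align*}
Thus the right side and $-6R^2$ have the same derivative.

\item At $t=0$ we have $H=0$, $H_t=S$, $H_{tt}=2S_t-2S$ and $R_t=2B-2R_0$. Thus the right side equals
\begin{align*}
2R_0S_t-2BS=2R_0(2B-3R_0+R_1)-4BR_0-2R_0R_1=-6R_0^2.
\end{align*}
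\end{enumerate}

\begin{thebibliography}{MKNI98}

\bibitem[ABM26]{ABM2026}
V. Agostiniani, S. Borghini, L. Mazzieri, \emph{Mass-type invariants in the presence of a cosmological constant}, arXiv:2603.01543.

\bibitem[A15]{A2015}
S. Alexakis, \emph{The Penrose inequality on perturbations of the Schwarzschild exterior}, arXiv:1506.06400.

\bibitem[Be97]{Be1997}
G. Bergqvist, \emph{On the Penrose inequality and the role of auxiliary spinor fields}, Class. Quantum Grav. 14 (1997).

\bibitem[BGH84]{BGH1984}
W. Boucher, G. W. Gibbons, G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984).

\bibitem[Bo01]{B2001}
R. Bousso, \emph{Bekenstein bounds in de Sitter and flat space}, J. High Energy Phys. 04 (2001), 035.

\bibitem[BK10]{BK2010}
H. L. Bray, M. A. Khuri, \emph{A Jang equation approach to the Penrose inequality}, Discrete Contin. Dyn. Syst. 27 (2010), 741--766.

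\bibitem[BMN11]{BMN2011}
S. Brendle, F. C. Marques, A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem[DT12]{DT2012}
C. De Lellis, P. M. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012).

\bibitem[GH77]{GH1977}
G. W. Gibbons, S. W. Hawking, \emph{Cosmological event horizons, thermodynamics, and particle creation}, Phys. Rev. D 15 (1977).

\bibitem[GPP05]{GPP2005}
G. W. Gibbons, M. J. Perry, C. N. Pope, \emph{Bulk/boundary thermodynamic equivalence, and the Bekenstein and cosmic-censorship bounds for rotating charged AdS black holes}, arXiv:hep-th/0506233.

\bibitem[GJ06]{GJ2006}
E. Gourgoulhon, J. L. Jaramillo, \emph{A 3+1 perspective on null hypersurfaces and isolated horizons}, Phys. Rep. 423 (2006).

\bibitem[GP09]{GP2009}
J. B. Griffiths, J. Podolsk\'y, \emph{Exact Space-Times in Einstein's General Relativity}, Cambridge University Press, 2009.

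\bibitem[HSN94]{HSN1994}
S. A. Hayward, T. Shiromizu, K. Nakao, \emph{A cosmological constant limits the size of black holes}, Phys. Rev. D 49 (1994), arXiv:gr-qc/9309004.

\bibitem[L22]{L2022}
P. Le, \emph{Linearised perturbation of constant mass aspect function foliation in Schwarzschild black hole spacetime}, arXiv preprint, September 2022.

\bibitem[L24]{L2024}
P. Le, \emph{Global existence and geometry of constant mass aspect function foliation in perturbed Schwarzschild spacetime}, arXiv:2404.17137.

\bibitem[LS34]{LS1934}
J. Leray, J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934).

\bibitem[LV83]{LV1983}
M. Ludvigsen, J. A. G. Vickers, \emph{An inequality relating total mass and the area of a trapped surface in general relativity}, J. Phys. A 16 (1983).

\bibitem[MKNI98]{MKNI1998}
K. Maeda, T. Koike, M. Narita, A. Ishibashi, \emph{Upper bound for entropy in asymptotically de Sitter space-time}, Phys. Rev. D 57 (1998), arXiv:gr-qc/9712029.

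\bibitem[MS16]{MS2016}
M. Mars, A. Soria, \emph{On the Penrose inequality along null hypersurfaces}, Class. Quantum Grav. 33 (2016), arXiv:1511.06242.

\bibitem[O26a]{O2026a}
OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[O26b]{O2026b}
OpenAI, \emph{Area-controlled end replacement and the Bondi Penrose inequality in the CKS class}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[O26c]{O2026c}
OpenAI, \emph{The nonmaximal anti-de Sitter Penrose inequality and original-data rigidity}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[P73]{P1973}
R. Penrose, \emph{Naked singularities}, Ann. New York Acad. Sci. 224 (1973).

\bibitem[S08]{S2008}
J. Sauter, \emph{Foliations of null hypersurfaces and the Penrose inequality}, doctoral thesis, ETH Z\"urich, 2008.

\bibitem[V62]{V1962}
I. N. Vekua, \emph{Generalized Analytic Functions}, Pergamon Press, 1962.

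\bibitem[WW26]{WW2026}
J. Wan, Y. Wang, \emph{The Gibbons--Penrose inequality in Minkowski spacetime}, arXiv:2611.08609.

\end{thebibliography}

\end{document}
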